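# Nonlinear scalar perturbations and strong cosmic censorship in the dimensionally reduced BTZ black hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study perturbations of the dimensionally reduced Bañados-Teitelboim-Zanelli (BTZ) black hole by a dilaton-coupled massless scalar field, keeping the full backreaction. We construct exact solutions that complete any finite superposition of left quasinormal modes and are analytic across the right Cauchy horizon near timelike infinity. We prove that every sufficiently small smooth perturbation approaches such a solution at any rate below that of the slowest right mode. Consequently the metric, dilaton and scalar extend across the Cauchy horizon in $C^k$ for every positive integer $k<\beta=2r_-/(r_+-r_-)$. For $k\ge2$, infinitely many of these extensions solve the field equations. For noninteger $\beta>1$ the range of $k$ is optimal. Classical strong cosmic censorship therefore fails near extremality on an open set of smooth data, at any prescribed finite order of differentiability.

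## I. INTRODUCTION

General relativity ceases to be predictive at a Cauchy horizon. The strong cosmic censorship conjecture [1] asserts that a generic perturbation makes such a horizon singular. Testing it requires following a perturbation through the nonlinear field equations, both outside and inside the black hole. Two-dimensional dilaton gravity is a natural setting for this. Reducing three-dimensional anti-de Sitter (AdS) gravity on a circle gives the Jackiw-Teitelboim (JT) model [2] and, when angular momentum is retained, its extension by Achúcarro and Ortiz [3]. The black hole of the latter model inherits the Cauchy horizon of the BTZ solution [4].

The linear problem is governed by two families of quasinormal modes (QNMs), a slowly decaying left family and a rapidly decaying right one. Dias, Reall and Santos [5] found that the left frequencies of the BTZ black hole coincide with zeros of an interior scattering coefficient. As a result, a test field of conformal dimension $\Delta$ is $C^k$ at the Cauchy horizon when $k<\Delta r_-/(r_+-r_-)$. Bhattacharjee, Sarkar and Bhattacharyya [6] obtained the same exponent for a dilaton-coupled test field in the reduced black hole, and Moitra [7] treated test fields on AdS$_2$.

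Less is known with backreaction. In numerical collapse of a rotating scalar field, Pandya and Pretorius [8] found bounded curvature at the Cauchy horizon for spins above about $0.6$. For charged black holes in four dimensions, Costa, Girão, Natário and Silva [9] and Rossetti [10] proved nonlinear extension theorems in which the behavior on the event horizon is assumed. Cicortas [11] proved weak cosmic censorship for the nonrotating circularly symmetric system in three dimensions. We know of no nonlinear proof of the violation suggested by [5,6].

The linear calculation does not settle the question. The left modes still dominate at late times, and their backreaction destroys the hypergeometric structure on which the coincidence rests. If their cubic self-interaction behaved like generic infalling radiation, the scalar would fail to be $C^3$ at the Cauchy horizon, however close the black hole was to extremality.

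The purpose of this work is to prove that, for the massless field, the cancellation survives exactly. In Sec. II we reduce the model to one evolution equation and state the result. In Sec. III we prove stability of the exterior. In Sec. IV we construct exact nonlinear QNMs and show that they control the late-time behavior. In Sec. V we continue the solution through the Cauchy horizon and show that its regularity is optimal. We close with a discussion. Two existence proofs are given in the appendices.

## II. THE DIMENSIONALLY REDUCED BTZ BLACK HOLE

### A. The model

We set the AdS radius to one and denote the dilaton by $r$. The action is

$$
S=\int d^2x\sqrt{-g}\,\big[rR+V(r)-r(\nabla\Phi)^2\big],\qquad V=2r-\frac{J^2}{2r^3}. \tag{2.1}
$$

It describes three-dimensional Einstein-scalar gravity with a rotational Killing vector and angular momentum $J$. For $J=0$ it is JT gravity with a dilaton-coupled scalar. Writing $t_{ab}=\partial_a\Phi\,\partial_b\Phi-\frac12g_{ab}(\nabla\Phi)^2$, the field equations are

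$$
E_{ab}\equiv\nabla_a\nabla_br-\tfrac12g_{ab}V+r\,t_{ab}=0,\qquad \nabla^a(r\nabla_a\Phi)=0. \tag{2.2}
$$

The dilaton equation $R=(\nabla\Phi)^2-V_r$ follows from the divergence of $E_{ab}$ wherever $dr\neq0$. The mass function $m$ satisfies

$$
m\equiv r^2+\frac{J^2}{4r^2}-(\nabla r)^2,\qquad \partial_am=2(r\,t_{ab}-E_{ab})\nabla^br. \tag{2.3}
$$

For $\Phi=0$ and $0<J<M$ we have the black hole

$$
ds^2=-f\,dt^2+\frac{dr^2}{f},\qquad f=\frac{(r^2-r_+^2)(r^2-r_-^2)}{r^2}, \tag{2.4}
$$

with $M=r_+^2+r_-^2$ and $J=2r_+r_-$. We define

$$
\kappa_\pm=\frac{r_+^2-r_-^2}{r_\pm},\quad \alpha_L=2(r_+-r_-),\quad \alpha_R=2(r_++r_-),\quad \beta=\frac{\alpha_R}{\kappa_-}=\frac{2r_-}{r_+-r_-}. \tag{2.5}
$$

### B. The scalar wave equation

Following Christodoulou's approach to spherical collapse [12], we eliminate the metric by integrating along null rays. In the ingoing gauge

$$
ds^2=-e^\sigma F\,dv^2+2e^\sigma dv\,dr, \tag{2.6}
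$$

the $rr$ component of $E_{ab}$, its trace and the scalar equation give

$$
\sigma_r=r\Phi_r^2,\qquad F_r=e^\sigma V,\qquad 2r\Phi_{vr}+\Phi_v+(rF\Phi_r)_r=0. \tag{2.7}
$$

By (2.3), the remaining equation is

$$
\mathcal E\equiv e^\sigma m_v-2r\Phi_v(\Phi_v+F\Phi_r)=0. \tag{2.8}
$$

Under (2.7), each of the two terms has $r$ derivative $2rF\Phi_r\Phi_{vr}$, so $\partial_r\mathcal E=0$. We impose the source-free condition $\Phi=O(r^{-2})$ and normalize $v$ by $\sigma\to0$ at infinity. Then (2.8) says only that $M=\lim_{r\to\infty}m$ is constant.

Let $x=1/r$ and $\Phi=x^2\psi$, and let a prime denote $\partial_x$. We introduce

$$
W=2x\psi'+3\psi,\qquad Z=\tfrac12(W+\psi),\qquad\text{so that}\qquad \psi(x)=\tfrac12\int_0^1s^{1/2}W(sx)\,ds. \tag{2.9}
$$

The whole system becomes

$$
W_v=(AZ)'\equiv\mathcal L_AW,\qquad A=x^2F=A_0+B[W], \tag{2.10}
$$

where $A_0=(1-r_+^2x^2)(1-r_-^2x^2)$ and

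$$
B=-2x^2\int_0^x\frac{e^{\sigma}-1}{s^3}\Big(1-\frac{J^2s^4}{4}\Big)ds,\qquad \sigma=-\int_0^xs^3Z^2\,ds. \tag{2.11}
$$

We work on $0\le x\le x_0=1/r_0$. Here $r_0\in(r_-,r_+)$ is close enough to $r_+$ that

$$
-1<A_0(x_0)<0,\qquad A_0'\le-2cx\quad\text{on }[0,x_0] \tag{2.12}
$$

for some $c>0$. The initial data consist of $M$ and an arbitrary smooth function $\psi_0(x)$ on the ingoing ray $v=0$. No boundary condition is needed at $r_0$, which lies in the trapped region.

### C. Statement of the result

**Theorem.** *Fix $0<J_*<M_*$ and a corresponding $r_0$. There are an integer $n_*$ and $\epsilon>0$ such that the following holds for smooth data with*

$$
|M-M_*|+|J-J_*|+\|\psi_0\|_{H^{n_*}}<\epsilon. \tag{2.13}
$$

*(i) There is a unique smooth solution for $v\ge0$, $r\ge r_0$. It converges exponentially, with all derivatives, to the black hole with parameters $M,J$.*

*(ii) Let $k$ be an integer with $1\le k<\beta$. The development has a segment of Cauchy horizon, issuing from timelike infinity, across which $g$, $r$ and $\Phi$ extend as $C^k$ fields. If $k\ge2$, infinitely many inequivalent extensions solve (2.2).*

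*(iii) If $\beta>1$, there are arbitrarily small data for which $\Phi\sim C(r-r_-)^\beta$, with $C\ne0$, along the outgoing rays that approach this segment. For noninteger $\beta$, the range of $k$ in (ii) therefore cannot be enlarged.*

## III. QUASINORMAL MODES AND EXTERIOR STABILITY

### A. An energy estimate

We use the enhancement of the redshift under differentiation [13], in a form adapted to (2.10). For $n\ge3$, let $X^n$ be the Hilbert space with norm

$$
\|W\|_n^2=\|xW^{(n)}\|^2+\|\Pi W\|^2. \tag{3.1}
$$

Here $\|\cdot\|$ is the $L^2(0,x_0)$ norm and $\Pi$ is the orthogonal projection onto polynomials of degree less than $n$. Hardy's inequality gives $H^n\subset X^n\subset H^{n-1}$ continuously. The embedding $X^n\subset X^{n-1}$ is then compact, because the weight $x$ makes the contribution of a neighborhood of $x=0$ uniformly small.

By (2.9), the map $W\mapsto\psi$ is bounded on $L^\infty$ and on each $H^n$. Moreover,

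$$
\|x\psi^{(n)}\|\le\frac1{2n}\|xW^{(n)}\|,\qquad \|x^{3/2}\psi^{(n+1)}\|\le\frac12\|x^{1/2}W^{(n)}\|. \tag{3.2}
$$

The first bound is Minkowski's inequality. For the second, square $W^{(n)}=2x\psi^{(n+1)}+(2n+3)\psi^{(n)}$, multiply by $x$ and integrate the cross term by parts. The terms left over are nonnegative.

The metric is smoother than the scalar. Write $\sigma=-x^4Q$, where $Q=\int_0^1s^3Z(sx)^2ds$. Since $(xQ)'=Z^2-3Q$, the function $xQ$ has one more derivative than $Z$. By (2.11), $(B/x^2)'$ is a smooth function of $x$ and $xQ$ that vanishes with $xQ$. The standard product and composition estimates therefore give, for $\|W\|_\infty\le1$,

$$
\|B\|_{C^2}\le C\|W\|_\infty^2,\qquad \|B\|_{H^{n+1}}\le C_n\|W\|_\infty\|W\|_n. \tag{3.3}
$$

In the same way, on bounded sets of $X^n$,

$$
\|B[W]-B[\tilde W]\|_{H^{n+1}}\le C_n(\|W\|_n+\|\tilde W\|_n)\|W-\tilde W\|_n. \tag{3.4}
$$

Now let $A=A_0+B$, where $B$ is any function with $B(0)=B'(0)=0$ and sufficiently small $C^2$ norm. Then $A'\le-cx$, $|A|\le1$, $A\ge1-Cx^2$ and $A(x_0)<0$. The terms of $\int x^2W^{(n)}(AZ)^{(n+1)}dx$ with at most one derivative on $A$ are

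$$
\frac12\int x^2W^{(n)}\Big[AW^{(n+1)}+A\psi^{(n+1)}+(n+1)A'\big(W^{(n)}+\psi^{(n)}\big)\Big]dx.
$$

We integrate the first term by parts, discard the nonpositive boundary term at $x_0$ and use (3.2). The result is at most

$$
\int\Big[-\frac x2A+\frac x4+\frac{2n+1}4x^2A'+Cx^2\Big](W^{(n)})^2dx\le\int\Big[-\frac x4-\frac{cn}2x^3+Cx^2\Big](W^{(n)})^2dx,
$$

with $C$ independent of $n$. The last bracket is at most $-(\sqrt{cn/2}-C)x^2$.

The terms with two or more derivatives on $A_0$, and the $\Pi$ part of the inner product, are bounded by $C_n\|W\|_n\|W\|_{n-1}$. By compactness this is at most $\|W\|_n^2+C_n\|W\|^2$. For the terms with two or more derivatives on $B$, we apply the product estimate to $B''$ and $Z$ in $H^{n-1}$. Altogether,

$$
\langle\mathcal L_AW,W\rangle_n\le-\Gamma_n\|W\|_n^2+C_n\|W\|^2+C_n\big(\|B\|_{C^2}\|W\|_n+\|B\|_{H^{n+1}}\|W\|_\infty\big)\|W\|_n, \tag{3.5}
$$

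where $\Gamma_n\to\infty$. When $B=B[W]$, the last term is at most $C_n\|W\|_\infty^2\|W\|_n^2$.

In Appendix A we deduce existence and uniqueness for (2.10) as long as $\|W\|_\infty$ stays small. We also show there that $\mathcal L\equiv\mathcal L_{A_0}$ generates a strongly continuous semigroup $e^{v\mathcal L}$ on $X^n$.

### B. Linear quasinormal modes

As in Warnick's work [14], we regard QNMs as eigenfunctions of the generator. We use the following standard result ([15], Sec. IV.2 and Theorem V.3.1). Suppose a generator differs by a compact operator from the generator of a semigroup of norm at most $e^{-\Gamma v}$, and let $\gamma<\Gamma$. Then its spectrum with real part at least $-\gamma$ consists of finitely many eigenvalues of finite algebraic multiplicity. Its semigroup equals their contribution plus an operator of norm $O(e^{-\gamma v})$.

This applies to $\mathcal L$ by (3.5), since the form $C_n\|W\|^2$ defines a compact operator on $X^n$. We take $n$ so large that $\Gamma_n>2\alpha_R$ and $n-2>\alpha_R/\kappa_+$, and solve $\mathcal LW=-\lambda W$ for $\operatorname{Re}\lambda<\alpha_R$.

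The radial equation has exponents $0,-2$ at $x=0$ and $0,\lambda/\kappa_+$ at the event horizon. An eigenfunction is $C^{n-2}$, so if it vanishes outside the horizon it vanishes everywhere. Outside, it must be a multiple of the normalizable solution [5,6,16]

$$
x^2\psi_\lambda=G^\lambda\,w\;{}_2F_1\Big(1-\frac\lambda{\alpha_L},\,1-\frac\lambda{\alpha_R};\,2;\,w\Big),\qquad w=\frac{r_+^2-r_-^2}{r^2-r_-^2}. \tag{3.6}
$$

Here $G^{\alpha_L}=(r^2-r_-^2)(r+r_+)^{-4r_+/\alpha_R}(r-r_-)^{-4r_-/\alpha_R}$ is positive and analytic on $[0,x_0]$.

For large $i$, the $i$th Taylor coefficient of the hypergeometric function is

$$
\frac{i^{-1-\lambda/\kappa_+}\,[1+O(1/i)]}{\Gamma(1-\lambda/\alpha_L)\,\Gamma(1-\lambda/\alpha_R)}. \tag{3.7}
$$

Its $(n-2)$th derivative is thus unbounded as $w\to1$ unless the series terminates. This gives $\lambda=l\alpha_L$ with $l=1,2,\dots$, the left QNMs. Each has a single smooth eigenfunction $W_l$, and $W_l(0)\neq0$.

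There are no Jordan blocks. Outside the horizon, a generalized eigenfunction would be a nonzero multiple of $\partial_\lambda\psi_\lambda$ plus a multiple of $\psi_\lambda$. The zeros of (3.7) in this range are simple, so $\partial_\lambda\psi_\lambda$ is not $C^{n-2}$ at $w=1$.

Hence, for every $\gamma<\alpha_R$ and all large $n$,

$$
e^{v\mathcal L}=\sum_{l\alpha_L\le\gamma}e^{-l\alpha_Lv}P_l+O(e^{-\gamma v})\quad\text{on }X^n, \tag{3.8}
$$

where $P_l$ is the spectral projection onto $W_l$.

### C. Nonlinear decay

Exterior stability for four-dimensional AdS black holes with symmetry was proved in [17]. Here it follows directly from (3.5) and (3.8).

Let a star denote quantities of the reference black hole. Put $\gamma_1=\frac23\alpha_{L*}$, fix a large $n$, take $n_*=n+3$ and define

$$
a(v)=\sup_{v'\le v}e^{\gamma_1v'}\|W(v')\|_n,\qquad b(v)=\sup_{v'\le v}e^{\gamma_1v'}\|W(v')\|_{n+2}.
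$$

Write (2.10) as $W_v=\mathcal L_*W+[(A-A_{0*})Z]'$. Duhamel's formula, (3.3) and (3.8) give

$$
a\le C\epsilon+C(\epsilon+b^2)b.
$$

The constants in (3.5) are uniform for nearby $M,J$. While $b$ is small, that estimate at order $n+2$ gives $b\le C(\epsilon+a)$. For small $\epsilon$, continuity now yields $b\le C\epsilon$ for all $v$, so the solution is global.

Since $\|W\|_\infty\to0$, the last term of (3.5) can eventually be absorbed at every higher order as well. Therefore

$$
\|W(v)\|_n=O(e^{-\alpha_Lv/2})\quad\text{for every }n. \tag{3.9}
$$

Time derivatives are controlled by (2.10). This proves part (i).

## IV. NONLINEAR QUASINORMAL MODES

### A. Exact solutions

The rate (3.9) is too slow to overcome the blueshift at the Cauchy horizon, and so is the rate $\alpha_L<\kappa_-$ of the leading mode. We need the slowly decaying part of the solution exactly.

We use the Gaussian gauge $ds^2=dy^2-N^2d\tau^2$, as in the Fefferman-Graham expansion [18]. Choose constants $(\delta,j)$ in one of two ways:

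$$
\text{left: }(r_+-r_-,\;r_+r_-),\qquad\text{right: }(r_++r_-,\;-r_+r_-). \tag{4.1}
$$

In both cases $M=2j+\delta^2$ and $J^2=4j^2$. The equations $E_{yy}=E_{y\tau}=0$ and the scalar equation read

$$
r_{yy}=(1-t_{yy})\,r-\frac{j^2}{r^3},\qquad \Big(\frac{r_\tau}N\Big)_y=-\frac{r\Phi_y\Phi_\tau}N,\qquad (rN\Phi_y)_y=\Big(\frac{r\Phi_\tau}N\Big)_\tau, \tag{4.2}
$$

with $t_{yy}=\frac12(\Phi_y^2+\Phi_\tau^2/N^2)$.

The first of these is an Ermakov-Pinney equation [19]. Its singular term can be removed even in the presence of matter, because it is equivalent to

$$
r_y=\nu r-\frac jr,\qquad \nu_y+\nu^2=1-t_{yy}. \tag{4.3}
$$

We now set

$$
\rho=e^{-2y},\qquad r^2=\frac p\rho,\qquad rN=\frac h{2\delta\rho},\qquad \nu=1+\chi,\qquad \theta=\rho\,\partial_\rho. \tag{4.4}
$$

Equations (4.2) become

$$
\begin{aligned}
\theta p&=j\rho-\chi p,\\
(\theta-1)\chi&=\tfrac12\chi^2+(\theta\Phi)^2+\delta^2\rho\,p\,\Phi_\tau^2/h^2,\\
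\theta h/h&=-\chi+p\,(2\,\Phi_\tau\,\theta\Phi-\chi_\tau)/p_\tau,\\
(\theta-1)(h\,\theta\Phi)&=\delta^2\rho\,(p\,\Phi_\tau/h)_\tau.
\end{aligned} \tag{4.5}
$$

The black hole is $\Phi=\chi=0$, $h=1$, $p=j\rho-\tau$. Its boundary and both horizons are straight lines ending at $\tau=\rho=0$, which represents timelike infinity. The only denominators in (4.5) are $h$ and $p_\tau$, and neither vanishes at that point. A single power series can therefore cover the boundary and both horizons.

In Appendix B we prove that, for every real polynomial $\varphi_0(\tau)$, the system (4.5) has a solution analytic near $\tau=\rho=0$ with

$$
\Phi=\rho\,\varphi_0(\tau)+O(\rho^2),\quad p=j\rho-\tau+O(\rho^2),\quad h=1+O(\rho),\quad \chi=O(\rho^2). \tag{4.6}
$$

It remains to check $E_{\tau\tau}=0$ in the physical sector $p,\rho>0$. Explicitly,

$$
\frac{E_{\tau\tau}}N=\Big(\frac{r_\tau}N\Big)_\tau-N_yr_y+N\Big(\frac V2+r\,t_{yy}\Big).
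$$

Compute $r_{yy\tau}$ from each of the first two equations in (4.2) and use the third. Since $r_\tau\neq0$, this gives $2N_{yy}/N=V_r-(\nabla\Phi)^2$. Differentiating the last display and substituting these four equations gives $\partial_y(E_{\tau\tau}/N)=0$.

On the other hand, (2.3) gives

$$
\frac{E_{\tau\tau}}N=\frac{h}{2\delta p_\tau}\Big[m_\tau-t_{y\tau}(r^2)_y+t_{yy}(r^2)_\tau\Big],\qquad m=(1-\nu^2)\frac p\rho+2j\nu+\frac{\delta^2p_\tau^2}{h^2}.
$$

By (4.6), both expressions are analytic in $(\tau,\rho)$. At $\rho=0$ we have $m=M$ and $E_{\tau\tau}/N=0$. Thus $E_{\tau\tau}$ vanishes near the boundary for $\tau<0$, and everywhere by analyticity. We have obtained exact solutions of (2.2), which we call left or right solutions according to (4.1).

### B. Null coordinates

Since $p_\tau\ne0$, we may use $p$ and $x=1/r$ as coordinates, with $\rho=px^2$. The null curves $h\,d\tau=\pm\delta r\,d\rho$ obey

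$$
\frac{dp}{dx}=2p\left[\frac{jx\mp\delta}{1\pm\delta x-jx^2}+O(p)\right]. \tag{4.7}
$$

For small $p$, the right side is analytic on any compact interval of $x$ where the denominator does not vanish.

With the upper sign, the denominator is $(1+r_+x)(1-r_-x)$ for left solutions and $(1+r_+x)(1+r_-x)$ for right solutions. Both are positive on $[0,x_0]$. We label these rays by the value $p=q\equiv e^{-2\delta v}$ at $x=0$. Then $p/q$ is positive and analytic in $(q,x)$.

At $x=0$ one finds $x^2ds^2=-dv^2-2\,dv\,dx$, which is the normalization of Sec. II B. Each exact solution therefore gives a solution $W^c$ of (2.10) for large $v$. It is analytic in $(q,x)$, vanishes at $q=0$, and satisfies

$$
W^c(v,0)=3q\,\varphi_0(-q). \tag{4.8}
$$

With the lower sign, the denominator for a left solution is $(1-r_+x)(1+r_-x)$, which has no zero for $r<r_+$. Label these outgoing rays by $u=-v$, evaluated where they cross $r=r_0$. Then $\Phi$ is analytic in $(e^{\alpha_Lu},r)$ for $r_-/2\le r\le r_0$ and small $e^{\alpha_Lu}$. So are the metric functions in the outgoing gauge, and all fields reduce to those of the black hole at $e^{\alpha_Lu}=0$. In particular, **left solutions are analytic across the right Cauchy horizon.**

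### C. Late-time behavior

We first determine how a left solution changes when a nonzero multiple of $\tau^{l-1}$ is added to $\varphi_0$. The difference of the two solutions is analytic in $q=e^{-\alpha_Lv}$. The nonlinearity in (2.10) is cubic, so the first nonzero Taylor coefficient of the difference is an eigenfunction of $\mathcal L$. This eigenfunction cannot vanish at $x=0$, so (4.8) fixes its order. The difference is

$$
b\,e^{-l\alpha_Lv}W_l+O(e^{-(l+1)\alpha_Lv}), \tag{4.9}
$$

and $b$ can be given any real value.

Now let $W$ be a solution from part (i). Suppose that, for some left solution $W^c$ and some $\gamma<\alpha_R$, the difference $D=W-W^c$ is $O(e^{-\gamma v})$ in every $X^n$. By (3.9), this holds initially with $W^c=0$ and $\gamma=\alpha_L/2$. From (3.3), (3.4) and (3.9),

$$
\|D_v-\mathcal LD\|_n\le C_n\big(\|W\|_{n+2}+\|W^c\|_{n+2}\big)^2\|D\|_{n+2}=O(e^{-(\gamma+\alpha_L)v}).
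$$

Choose $\gamma<\gamma'<\min(\gamma+\alpha_L,\alpha_R)$. Duhamel's formula and (3.8) give

$$
D=\sum_{l\alpha_L\le\gamma'}b_l\,e^{-l\alpha_Lv}W_l+O(e^{-\gamma'v}).
$$

Terms with $l\alpha_L<\gamma$ vanish by hypothesis, so at most one term remains. We remove it by changing one coefficient of $\varphi_0$ according to (4.9). The error introduced decays at the rate $(l+1)\alpha_L>\gamma'$. The hypothesis therefore holds with $\gamma'$ in place of $\gamma$.

After finitely many steps we conclude that, **for every $\gamma'<\alpha_R$, there is a left solution with**

$$
W-W^c=O(e^{-\gamma'v}) \tag{4.10}
$$

together with all derivatives, uniformly for $r\ge r_0$.

## V. THE INNER HORIZON AND STRONG COSMIC CENSORSHIP

### A. The interior equations

Fix an integer $k$ with $1\le k<\beta$. Choose rates

$$
k\kappa_-<\gamma<\gamma'<\alpha_R
$$

and a left solution satisfying (4.10). We mark its fields with a superscript $c$.

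For large $v$, the curve $\Sigma=\{r=r_0\}$ is spacelike. As in Sec. IV B, we label outgoing rays by $u=-v$ on $\Sigma$. Thus $u$ increases to the future, and $u\to-\infty$ at the event horizon. In the coordinates $(u,r)$, Eqs. (2.6)-(2.8) hold with $u$ in place of $v$.

On $\Sigma$, the induced metric, $(\nabla r)^2$ and $\nabla r\cdot\nabla\Phi$ do not depend on the gauge. Hence $\Phi$, $\sigma$ and $F$ keep their values, $\Phi_r$ is replaced by $\Phi_r+2\Phi_v/F$, and $\mathcal E$ still vanishes. With $Y=\sqrt r\,\Phi$, the equations are

$$
2Y_{ur}+(FY_r)_r=\bar VY,\qquad \sigma_r=\Big(Y_r-\frac Y{2r}\Big)^2,\qquad F_r=e^\sigma V, \tag{5.1}
$$

where $\bar V=F_r/2r-F/4r^2$. Since $F\ne0$ on $\Sigma$, they determine all $r$ derivatives there. By (4.10), these data differ from those of the left solution by $O(e^{\gamma'u})$.

Define

$$
\Xi=\partial_r^kY,\qquad U=(\sigma,F,Y,\dots,\partial_r^{k-1}Y),\qquad T=\partial_u+\tfrac12F\partial_r.
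$$

For $l\le k$, the derivative $\partial_r^lF$ is a smooth function of $r$ and $U$. Differentiating the wave equation $k-1$ times therefore gives the closed system

$$
\partial_rU=\mathcal H(r,U,\Xi),\qquad T\Xi+\frac k2F_r\,\Xi=\mathcal G(r,U), \tag{5.2}
$$

with $\mathcal H$ and $\mathcal G$ smooth.

### B. Continuation through the Cauchy horizon

We solve (5.2) on a domain that reaches beyond the Cauchy horizon. This idea, and the conversion of decay into regularity at the rate $\kappa_-$, come from the linear analysis of Hintz and Vasy [20]. Consider the strip and weight

$$
u\le u_0,\qquad r_1\equiv r_--K^{-2}\le r\le r_0,\qquad \omega=e^{\gamma u+K(r_0-r)}.
$$

We first choose $K$ large and then $-u_0$ large. The constants $C$ below are independent of both.

Let $\mathcal S$ be the set of continuous $\Xi$ with $|\Xi-\Xi^c|\le\omega$. Given $\Xi\in\mathcal S$, integrate the first equation of (5.2) from $\Sigma$. We may assume $|U-U^c|\le\omega/K$ on $\Sigma$, because $\gamma'>\gamma$. Gronwall's inequality then gives

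$$
|U-U^c|\le C\omega/K \tag{5.3}
$$

throughout the strip. In particular, $F\to f$ and $F_r\to f_r$ uniformly as $u_0\to-\infty$.

With this $U$, solve the second equation of (5.2) for a new function $\tilde\Xi=\Xi^c+\omega d$. Subtracting the equation for $\Xi^c$ and using (5.3), we get

$$
Td+\mu d=O(1/K),\qquad \mu=\gamma+\frac k2F_r-\frac K2F. \tag{5.4}
$$

We claim that $\mu\ge c_0\equiv(\gamma-k\kappa_-)/4$. It is enough to obtain $\mu\geq2c_0$ with $f$ in place of $F$.

- Since $f_r(r_-)=-2\kappa_-$, we have $\gamma+\frac k2f_r\ge3c_0$ in a fixed neighborhood of $r_-$.
- In that neighborhood, $-Kf/2$ is nonnegative for $r\ge r_-$ and is $O(1/K)$ for $r_1\le r<r_-$.
- On the rest of $[r_-,r_0]$, the term $-Kf/2$ is positive and dominates for large $K$.

Since $F(r_0)<0<F(r_1)$, the characteristics of $T$ enter the strip through both sides. At $r_0$ we use the data on $\Sigma$, for which $|d|\le1$. At $r_1$ we prescribe an **arbitrary** smooth compactly supported function $d_1(u)$ with $|d_1|\le1$. On a characteristic that meets neither side in the past, we take the bounded solution, integrating from $u=-\infty$. Then (5.4) gives

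$$
|d|\le\max\{1,\;C/(c_0K)\}=1.
$$

Thus $\Xi\mapsto\tilde\Xi$ maps $\mathcal S$ into itself.

This map is continuous for locally uniform convergence, and its image is locally equicontinuous. To see this, write $d$ as an integral along the characteristic. Times earlier than $u-t$ contribute $O(e^{-c_0t})$. On the remaining finite interval, the coefficients depend continuously on $\Xi$ and are Lipschitz in $r$ uniformly on $\mathcal S$, and the characteristics cross the sides transversally. The Arzelà-Ascoli and Schauder-Tychonoff theorems now provide a fixed point.

The fixed point solves the wave equation differentiated $k-1$ times in $r$. The less differentiated equations hold on $\Sigma$, so integration in $r$ recovers (5.1).

By construction, $Y$, $\sigma$ and $F$ have $k$ continuous $r$ derivatives. For the remaining derivatives, note that

$$
\partial_r(TY)=\tfrac12\bar VY,\qquad TY_r=\tfrac12(\bar VY-F_rY_r),\qquad [\partial_r,T]=\tfrac12F_r\partial_r.
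$$

Apply $T$ repeatedly to these relations and to the radial equations in (5.1), and integrate from $\Sigma$. By induction on $i$, the functions $T^iY$, $T^i\sigma$ and $T^iF$, taken in that order, have $k$ continuous $r$ derivatives. Since $\partial_u=T-\frac12F\partial_r$, the metric and scalar are $C^k$ on the whole strip.

For $k\ge2$, the identity $\partial_r\mathcal E=0$ shows that they solve all of (2.2) classically.

### C. Violation of strong cosmic censorship

We now locate the Cauchy horizon. The function $F$ can vanish only near $r_-$, where $F_r<0$ and characteristics separate exponentially toward the past. At most one characteristic therefore stays in the strip as $u\to-\infty$. One does stay, because those leaving through $r_0$ and those leaving through $r_1$ form disjoint nonempty open sets. Call it $r=r_{CH}(u)$.

The past of any point with $r>r_{CH}(u)$ meets $\Sigma$ in a compact interval. In this region the two equations (5.2) alternately raise the number of continuous $r$ derivatives of $\Xi$ and $U$, so the solution is smooth. It satisfies (2.2) there, also for $k=1$. By uniqueness for the Cauchy problem, it is the development of the data on $\Sigma$ and is independent of $d_1$.

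The ingoing rays accumulate on $r=r_{CH}(u)$ as $v\to\infty$. Outgoing rays reach this curve at a finite value of the affine parameter $\int e^\sigma dr$. It is therefore a segment of the right Cauchy horizon, and the strip is a $C^k$ extension across it. In particular, the mass function, the stress tensor and the curvature $R=(\nabla\Phi)^2-V_r$ have finite limits there.

Different choices of $d_1$ give different values of $\partial_r^k(\sqrt r\,\Phi)$ at $r=r_1$ on the same outgoing ray. The corresponding extensions are inequivalent. This proves part (ii).

### D. Optimality of the exponent

Take the right solution with $\varphi_0=1$. Its ingoing denominator in (4.7) has no positive zero, so the solution is analytic in $(e^{-\alpha_Rv},x)$ for $0\le x\le2/r_-$ and large $v$. On $r_-/2\le r\le r_0$ we have

$$
\Phi=e^{-\alpha_Rv}\big[\phi(r)+O(e^{-\alpha_Rv})\big],\qquad F=f+O(e^{-2\alpha_Rv}),\qquad \phi>0.
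$$

A translation of $v$ makes its initial data as small as we wish.

Let $X(r)$ be the smooth solution of $fX_r=-2\kappa_-X$ with $X(r_-)=0$ and $X_r(r_-)=1$. Along an outgoing ray, $dr/dv=F/2$, so

$$
\frac d{dv}\big(e^{\kappa_-v}X\big)=O\big(e^{(\kappa_--2\alpha_R)v}\big).
$$

For $\beta>1$ the right side is integrable. If the ray leaves $\Sigma$ at a late time $v_0$, then $e^{\kappa_-v}X$ tends to $e^{\kappa_-v_0}[X(r_0)+O(e^{-2\alpha_Rv_0})]>0$. Hence $r-r_-$ is asymptotic to a positive multiple of $e^{-\kappa_-v}$, and

$$
\Phi\sim C\,(r-r_-)^\beta,\qquad C>0. \tag{5.5}
$$

By part (ii), $r-r_-$ is asymptotically proportional to the affine distance from the Cauchy horizon. In a $C^k$ extension through which the ray continues, $\Phi$ is a $C^k$ function of that distance. For noninteger $\beta<k$, Taylor's theorem contradicts (5.5). This proves part (iii).

## VI. DISCUSSION

We have shown that the exponent found for test fields in [5,6] governs the full nonlinear theory with a massless scalar. In terms of the conserved charges, the condition $k<\beta$ is

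$$
\frac JM>\frac{k(k+2)}{k^2+2k+2}. \tag{6.1}
$$

For $J/M>3/5$, the curvature is bounded on the initial segment of the Cauchy horizon and there is no mass inflation. This agrees with the threshold seen numerically in [8] for a related matter model. For $J/M>4/5$, an open set of data has infinitely many continuations as classical solutions. Any finite order of differentiability is reached sufficiently near extremality. No decay law on the event horizon is assumed. The region considered depends only on the data on one ingoing ray, so the conclusion is unaffected by how those data are completed toward the other boundary.

The mechanism is the substitution (4.3). It makes the field equations regular enough at timelike infinity for the left modes and all their interactions to sum to an analytic solution. For $J=0$, the same construction gives exact nonlinear completions of the JT modes $\omega=-2ir_+(n+1)$ computed in [6].

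The theorem also holds in three dimensions for rotationally symmetric data. The lifted metric is $g+r^2(d\vartheta+\mathcal A\,du)^2$ with $\mathcal A_r=Je^\sigma/r^3$, which is again $C^k$.

Several questions remain. We have not treated massive fields, large data or perturbations that break rotational symmetry. Optimality has been shown by examples, and we have not proved that (5.5) describes the generic loss of smoothness. Our data are smooth, so the result is compatible with the rough version of the conjecture discussed in [5]. Finally, the analysis is classical. Quantum effects at this horizon have been studied in [5,6,21,22], and several of these works argue that they restore censorship. Our result shows that, for smooth data in this model, classical backreaction cannot do so.

## APPENDIX A: EXISTENCE OF THE EXTERIOR SOLUTION

We use the Galerkin method, in the spirit of [23]. Multiply $B[W]$ by a Lipschitz cutoff function of $\|W\|_\infty$ that equals one near zero and has small support. Call the resulting right side of (2.10) $\mathcal N(W)$. By (3.3) and (3.5),

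$$
\langle\mathcal N(W),W\rangle_n\le C_n\|W\|_n^2
$$

for all smooth $W$.

Fix $n\ge5$. As a basis, take the polynomials of degree less than $n$, together with countably many functions $e$ with $\Pi e=0$ whose $n$th derivatives span a dense subspace of $C_c^\infty(0,x_0)$. The Galerkin approximations exist for all $v$ and are bounded in $X^n$ on bounded time intervals.

Integration by parts gives $|\langle\mathcal N(W),e\rangle_n|\le C_e\|W\|_{H^1}$ for each basis function. Each component is therefore equicontinuous in $v$. A subsequence converges weakly in $X^n$ and strongly in $H^{n-2}$, locally uniformly in $v$. For the limit, both $\partial_x^n$ and $\Pi$ annihilate $W_v-\mathcal N(W)$, so this quantity vanishes.

The difference $D$ of two solutions obeys

$$
D_v=\mathcal L_AD+[(A-\tilde A)\tilde Z]'.
$$

Equations (3.3)-(3.5) at order $n-2$ and Gronwall's inequality give uniqueness. Since $n$ is arbitrary, smooth data give a solution that is smooth in $x$. While the cutoff is inactive, it solves (2.10) and is smooth in $v$ as well.

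For $B=0$, the same argument gives linear solution operators of norm at most $e^{C_nv}$. They extend by density to a strongly continuous semigroup on $X^n$. Smooth functions are dense and invariant, so they form a core for its generator.

## APPENDIX B: CONVERGENCE OF THE NONLINEAR MODES

We use a version of the classical majorant method. Put $z=\sqrt\rho$. For a small $\eta>0$ and $a=0,1,2$, let $\mathcal B^a$ be the space of series $\phi=\sum\phi_{il}\tau^iz^l$ with finite norm

$$
\|\phi\|_{\mathcal B^a}=\sum_{i,l\ge0}|\phi_{il}|\,(1+l)^a\,\eta^l\binom{i+l}{i}^{-1}.
$$

The weights are submultiplicative, so each $\mathcal B^a$ is a Banach algebra. Its elements converge for $|\tau|<1/2$ and $|z|<\eta/2$. Evaluating the operators on monomials gives three facts:

- Multiplication by $z$ on $\mathcal B^a$, and $z\partial_\tau:\mathcal B^{a+1}\to\mathcal B^a$, have norm $O(\eta)$.
- The maps $\theta:\mathcal B^{a+1}\to\mathcal B^a$ and $(\theta+1)^{-1},(\theta+\frac12)^{-1}:\mathcal B^1\to\mathcal B^2$ are bounded uniformly in $\eta$.
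- So is $[\theta(\theta+1)]^{-1}:\mathcal B^0\to\mathcal B^2$ on series that vanish at $z=0$.

Write

$$
p=j\rho-\tau+\rho\hat p,\qquad h=1+\rho\hat h,\qquad \chi=z^3\hat\chi,\qquad \Phi=\rho\varphi,\qquad \varphi=\varphi_0+\hat\varphi,
$$

with $\hat\varphi=0$ at $z=0$. Then (4.5) becomes

$$
\begin{aligned}
(\theta+1)\hat p&=-z\hat\chi p,\\
(\theta+\tfrac12)\hat\chi&=\tfrac12z^3\hat\chi^2+z[(\theta+1)\varphi]^2+\delta^2zp\,(z\varphi_\tau)^2/h^2,\\
(\theta+1)\hat h&=-zh\hat\chi+\frac{hp}{p_\tau}\big[2z\,(z\varphi_\tau)(\theta+1)\varphi-z\hat\chi_\tau\big],\\
\theta(\theta+1)\hat\varphi&=\frac1h\Big[\delta^2z\partial_\tau\Big(\frac{p\,z\varphi_\tau}h\Big)-z^2\,[(\theta+1)\hat h]\,(\theta+1)\varphi\Big].
\end{aligned}
$$

Let the four hatted unknowns lie in the unit ball of $\mathcal B^2$. For small $\eta$, Neumann series show that $h$ is invertible in $\mathcal B^2$ and $p_\tau=-1+z(z\hat p_\tau)$ is invertible in $\mathcal B^1$.

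The first three right sides lie in $\mathcal B^1$. The fourth lies in $\mathcal B^0$ and vanishes at $z=0$. Every term contains a factor $z$ or $z\partial_\tau$, so all norms and Lipschitz constants are $O(\eta)$, with constants depending on $\varphi_0$. Inverting the operators on the left therefore gives a contraction of the unit ball for small $\eta$.

The iteration starting from zero keeps $\hat\chi$ odd in $z$ and the other unknowns even. Hence $p$, $h$, $\chi$ and $\Phi$ are analytic in $(\tau,\rho)$ and satisfy (4.6).
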